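\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem*{Maintheorem}{Main Theorem}
\newtheorem{T}{Theorem}[section]
\newtheorem{Proposition}[T]{Proposition}
\newtheorem{Lemma}[T]{Lemma}
\newtheorem{Remark}[T]{Remark}
\newtheorem{Definition}[T]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cc}{\mathcal C}
\newcommand{\cl}{\mathcal L}
\newcommand{\ba}{\mathbf a}
\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Weak expansion without slow recurrence]{SRB measures for weakly expanding maps\\ without slow recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a weakly expanding $C^\infty$ map of a compact manifold has finitely many SRB measures and a global Markov structure with integrable time function. Nothing is assumed about the critical set or about the recurrence to it. For $C^r$ maps the same holds above a sharp threshold. Weak expansion cannot be replaced by positivity of the Lyapunov exponents: we construct a $C^\infty$ covering map of $\TT^3$ with positive exponents, and a $C^\infty$ diffeomorphism of $\TT^4$ with nonzero exponents, Lebesgue almost everywhere, which have no physical measure.
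\end{abstract}

\maketitle

\section{Introduction}

A theorem of Keller \cite{Ke} says that a non-flat multimodal map with negative Schwarzian derivative has an absolutely continuous invariant probability (an \emph{acip}) as soon as its upper Lyapunov exponent is positive almost everywhere. In higher dimension the role of $|Df|$ is played by the conorm $m(A)=\min_{|v|=1}|Av|$, and Keller's hypothesis becomes the \emph{weak expansion} condition
\begin{equation}\label{weak}
\limsup_{n\to\infty}\frac1n\sum_{j=0}^{n-1}\log m\big(Df(f^j(x))\big)\ge\lambda>0 .
\end{equation}

Alves, Bonatti and Viana \cite{ABV} constructed acips assuming (\ref{weak}) with a lower limit. Pinheiro \cite{P1} proved that the upper limit is enough, and that it gives a global Markov structure with integrable time function. Both theorems make two more assumptions on the critical set $\cc$. It must be \emph{non-degenerate} (see Section~\ref{s.markov}), and it must satisfy the \emph{slow approximation condition}: for each $\epsilon>0$ there is $\delta>0$ such that, almost everywhere,
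\begin{equation}\label{slow}
\limsup_{n\to\infty}\frac1n\sum_{j=0}^{n-1}-\log\dist_\delta(f^j(x),\cc)\le\epsilon .
\end{equation}
Here $\dist_\delta$ equals $\dist$ when this is at most $\delta$, and equals $1$ otherwise. The later work on inducing schemes \cite{P2,ADL} also deals with non-degenerate critical sets.

More recently, Yomdin's theory \cite{Yo} has been used to construct SRB measures for surface diffeomorphisms by Burguet \cite{B2}, and for diffeomorphisms in any dimension by Ben Ovadia and Burguet \cite{BB}. For maps with critical points, the result closest to ours is due to Delplanque \cite{De}: for a $C^r$ map of the interval or the circle, almost every point whose exponent exceeds $R(f)/r$ is in the basin of an acip, where $R(f)$ is the growth rate of the derivative. (A work of Delplanque on surface endomorphisms is cited in \cite{DL}. We have not seen it, and it may overlap with the two-dimensional case of Theorem~\ref{SRB}.)

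Our first aim is to remove both assumptions on the critical set from Pinheiro's theorem, in every dimension. One would then like to replace (\ref{weak}) by the positivity of all Lyapunov exponents. This is the expanding case of Viana's conjecture \cite{V} that a smooth map with only nonzero exponents at Lebesgue almost every point has an SRB measure. Our second aim is to show that this last step is impossible, even for $C^\infty$ maps with no critical points.

\subsection{Statement of results}
Let $M$ be a compact boundaryless Riemannian manifold of dimension $d\ge1$, with normalized volume $\leb$. Let $f:M\to M$ be of class $C^r$, where $r\ge2$ is an integer or $\infty$. The \emph{basin} of an invariant probability $\mu$ is the set of $x$ such that $\frac1n\sum_{j<n}\delta_{f^j(x)}\to\mu$. As in \cite{P1}, we call $\mu$ \emph{physical}, or \emph{SRB}, if its basin has positive volume. Put $m_p(x)=m(Df^p(x))$ and
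$$
\lambda_p(x)=\limsup_{n\to\infty}\frac1{np}\sum_{j=0}^{n-1}\log m_p(f^{pj}(x)),\qquad
R(f)=\limsup_{p\to\infty}\frac1p\log^+\max_M m_p .
$$
Thus $R(f)\le\log^+\|Df\|_\infty$, and $R(f)/r=0$ if $r=\infty$. We call $\mu$ \emph{expanding} if all its exponents are positive, that is, $\lim\frac1n\log m_n>0$ $\mu$-almost everywhere.

\begin{Theorem}\label{SRB}
Let $f$ be a $C^r$ map, $2\le r\le\infty$. Let $p\ge1$, $\lambda>R(f)/r$ and $H=\{\lambda_p\ge\lambda\}$. Then:
\begin{enumerate}
\item[(a)] there are finitely many ergodic expanding acips whose basins contain Lebesgue almost every point of $H$;
\item[(b)] the slow approximation condition to the critical set of $f$ holds on $H$, and the upper limits defining the $\lambda_k$, $k\ge1$, are limits almost everywhere on $H$.
\end{enumerate}
\end{Theorem}

So slow approximation is now a conclusion. The threshold is optimal in every dimension, see Remark~\ref{sharp}. When $H$ has full measure we get an induced Markov map on the whole manifold (the definition is recalled in Section~\ref{s.markov}).

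\begin{Maintheorem}
If the set $H$ of Theorem~\ref{SRB} has full Lebesgue measure, then $f$ has a global Markov structure with integrable time function. In particular, this is so for every $C^\infty$ map such that $f$, or some fixed iterate, satisfies (\ref{weak}) almost everywhere.
\end{Maintheorem}

Both results follow from a criterion which is also necessary. For $r<\infty$ and $0<\delta\le1$ let
$$
\gamma_\delta(t)=t-\frac{(\log\delta-t)^+}{r-1},\qquad
\Lambda_{p,\delta}(x)=\limsup_{n\to\infty}\frac1{np}\sum_{j=0}^{n-1}\gamma_\delta\big(\log m_p(f^{pj}(x))\big).
$$

\begin{Theorem}\label{criterion}
Let $f$ be a $C^r$ map, $2\le r<\infty$. For any $p\ge1$, $\delta\in(0,1]$ and $\lambda>0$, the conclusions of Theorem~\ref{SRB} and of the Main Theorem hold with $H=\{\Lambda_{p,\delta}>\lambda\}$. Conversely, if $f$ has an ergodic expanding acip, then one of these sets has positive Lebesgue measure.
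\end{Theorem}

For maps which are $C^2$ on all of $M$, Theorem~\ref{criterion} contains the Main Theorem of \cite{P1} (Remark~\ref{contains}). That theorem also allows singular points, where $f$ is not smooth, and we do not treat them. Some hypothesis on them is unavoidable, because there are piecewise $C^r$ uniformly expanding maps with no acip \cite{Ts,Bz}.

The last result shows that the averages in (\ref{weak}) cannot be replaced by Lyapunov exponents.

\begin{Theorem}\label{example}
There exist
\begin{enumerate}
\item[(a)] a $C^\infty$ covering map $f$ of $\TT^3$ such that, for Lebesgue almost every $z$ and every $v\ne0$,
$$\lim_{n\to\infty}\frac1n\log|Df^n(z)v|=\frac{\log2}3;$$
\item[(b)] a $C^\infty$ diffeomorphism $f$ of $\TT^4$ such that, for Lebesgue almost every $z$, this limit exists for every $v\neq0$, and equals $-\log K$ on a line and $\frac13\log K$ outside it, where $K=(3+\sqrt5)/2$.
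\end{enumerate}
In both cases Lebesgue almost every point belongs to no basin, and every invariant probability is singular and has a zero exponent. In particular $f$ has no physical measure, no acip and no hyperbolic measure.
\end{Theorem}

Thus Viana's conjecture is false, whether SRB measures are taken to be physical measures or hyperbolic measures with absolutely continuous unstable conditionals. The examples do have non-physical, non-hyperbolic measures with absolutely continuous unstable conditionals. They are consistent with the version of the conjecture proved in \cite{BB}, where the exponents are replaced by stronger quantities built from Birkhoff averages. Products with the doubling map give covering maps with positive exponents and no physical measure on every $\TT^d$, $d\ge3$. We do not know whether (a) can happen on a surface.

The proof of Theorem~\ref{criterion} combines hyperbolic times \cite{Al,ABV} with an inequality of Lasota--Yorke type \cite{LY,GB}. Replacing the map by a Taylor polynomial at small scales is Yomdin's idea, and sorting points by the size of the derivative, at a cost $1/(r-1)$, comes from \cite{B1,B2,De}. We need these ideas only along line segments, so no reparametrization lemma is used. The upper limit is handled by an exponential moment estimate (Proposition~\ref{BV}). The Markov structure is then obtained from Pinheiro's theorem, applied with an artificially enlarged critical set. In Theorem~\ref{example} we exchange directions by small perturbations, as Ma\~n\'e and Bochi do in the $C^1$ topology \cite{Bo}. We make the perturbations $C^\infty$ by placing them along wandering orbits, in the spirit of Colli and Vargas \cite{CV}.

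\section{Hyperbolic Times}\label{s.hyp}

Fix $f,r,p,\delta,\lambda$ as in Theorem~\ref{criterion}. The function $\gamma_\delta$ is increasing and $2$-Lipschitz, $\gamma_\delta(t)\le t$, and $\gamma_{\delta^q}(t_1+\dots+t_q)\ge\sum_i\gamma_\delta(t_i)$. The conorm is supermultiplicative and bounded above. Hence
\begin{equation}\label{multiples}
\Lambda_{pq,\delta^q}\ge\Lambda_{p,\delta}\quad\text{and}\quad\lambda_{pq}\ge\lambda_p\qquad(q\ge1).
\end{equation}
So we may assume that $p$ is as large as we like. Write
$$g=f^p,\quad m=m_p,\quad J=|\det Dg|,\quad\cc=\{m=0\},\quad\gamma=\gamma_\delta,$$
$$c=p\lambda/2,\qquad T=1+p\max\{1,\log\|Df\|_\infty\},$$
so that $\|Dg\|\le e^{T-1}$. Let $M^*$ be the set of points whose $g$-orbit avoids $\cc$. It contains $H$. In this section $C,C_0$ denote constants depending only on $M$ and $r$, whereas $B,B_0,B_1,B_2$ may also depend on $g$ and $\delta$.

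A \emph{letter} is an integer $a\le T$. Put
$$w_a=(1-|\log m-a|)^+,\qquad\Gamma_a=\{|\log m-a|\le1\}.$$
Each $w_a$ is Lipschitz and supported in the compact set $\Gamma_a\subset M\setminus\cc$, and $\sum_aw_a=1$ outside $\cc$. For a Lipschitz function $u\ge0$ set
$$\var(u)=\int|\nabla u|\,d\leb,\qquad \cl_au(y)=\sum_{x\in\Gamma_a,\ g(x)=y}\frac{w_a(x)u(x)}{J(x)} .$$
Then $\cl_au$ is Lipschitz and $\|\cl_au\|_1=\int w_au\,d\leb$.

\begin{Lemma}\label{matrix}
Let $a$ be a letter, and let $A:[0,\ell]\to\RR^{d\times d}$ be $C^{r-1}$, with $\|A\|\le e^{T-1}$ and $\ell^{r-1}\|A^{(r-1)}\|\le e^{a-1}/2$. If $\Gamma=\{t:|\log m(A(t))-a|\le1\}$, then
$$\int_\Gamma\big|(\log m(A))'\big|+\big|(\log|\det A|)'\big|\,dt\le C(T+|a|).$$
\end{Lemma}

\begin{proof}
Write $A=P+E$, where $P$ is the Taylor polynomial of degree $r-2$ at $0$. Then $\|E\|$ and $\ell\|E'\|$ are at most $e^{a-1}/2$. On $\Gamma$ we have $\|A^{-1}\|\le e^{1-a}$, so $A^{-1}E$ and $EA^{-1}$ have norm at most $1/2$. Therefore $Q=P^{-1}$ exists on $\Gamma$, $\|Q\|\le2e^{1-a}$, and
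$$A^{-1}=(I-A^{-1}E)Q=Q(I-EA^{-1}).$$
Using $Q'=-QP'Q$ we obtain
\begin{align*}
(A^{-1})'&=(I-A^{-1}E)\,Q'\,(I-EA^{-1})-A^{-1}E'A^{-1},\\
(\log|\det A|)'&=(\log|\det P|)'+\tr\big(E(I-A^{-1}E)Q'\big)+\tr(A^{-1}E').
\end{align*}
Since $|(\log m(A))'|\le m(A)\|(A^{-1})'\|$ almost everywhere, the integrand is at most
$$|(\log|\det P|)'|+Ce^a\|Q'\|+C/\ell .$$
Each entry of $Q$, and also $|\det P|$, is either constant or takes every value at most $2dr$ times. So the integral over $\Gamma$ of the modulus of the derivative of an entry of $Q$, or of $\log|\det P|$, is at most $2dr$ times the length of its range on $\Gamma$. This length is at most $Ce^{-a}$ for the entries of $Q$. It is at most $C(T+|a|)$ for $\log|\det P|$, because on $\Gamma$ the singular values of $P$ lie between $e^{a-1}/2$ and $e^T$.
\end{proof}

In the next inequality it is essential that $C_0$ does not depend on $g$.

\begin{Proposition}\label{LY}
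There are $C_0$ and $B$ such that, for every letter $a$ and every Lipschitz $u\ge0$,
$$\var(\cl_au)\le\kappa_a\big(\var(u)+B\|u\|_1\big),\qquad\text{where }\kappa_a=C_0(T+|a|)e^{-\gamma(a)}.$$
\end{Proposition}

\begin{proof}
Let $D=|\nabla\log m|+|\nabla\log J|$. Differentiating along the inverse branches of $g$ and changing variables, we get
\begin{equation}\label{LY1}
\var(\cl_au)\le\int\frac Jm\Big|\nabla\frac{w_au}J\Big|\le e^{1-a}\Big(\var(u)+\int_{\Gamma_a}uD\Big).
\end{equation}
Cover $M$ by finitely many closed unit cubes in smooth charts, independently of $g$, and cut each of them into subcubes of side $\ell=1/N$. If $N$ is larger than some $N_0(g)$, then each subcube and its $g$-image lie in the domains of smooth orthonormal frames taken from a fixed finite list. The matrix $A$ of $Dg$ in these frames satisfies $m=m(A)$ and $J=|\det A|$, and its $C^{r-1}$ norm is at most some $B_0$. Take the least $N\ge N_0$ with $B_0N^{1-r}\le e^{a-1}/2$. Then $N\le B\max\{1,e^{-a/(r-1)}\}$.

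Let $I$ be a segment crossing a subcube parallel to the $i$-th axis. We have $\sup_Iu\le\int_I(|\partial_iu|+Nu)$, so Lemma~\ref{matrix} gives
$$\int_{I\cap\Gamma_a}u\,\big(|\partial_i\log m|+|\partial_i\log J|\big)\le C(T+|a|)\int_I(|\partial_iu|+Nu).$$
Integrating over the segments, and adding over $i$ and over the subcubes, we find
$$\int_{\Gamma_a}uD\le C(T+|a|)\big(\var(u)+N\|u\|_1\big).$$
Insert this in (\ref{LY1}). It remains to note that $e^{-a}\le e^{-\gamma(a)}$ and that $e^{-a}\max\{1,e^{-a/(r-1)}\}\le\delta^{-1/(r-1)}e^{-\gamma(a)}$.
\end{proof}

\begin{Definition}
A word $\ba=a_0\dots a_{n-1}$, $n\ge1$, is \emph{good} if $\sum_i\gamma(a_i)\ge cn$. It is \emph{hyperbolic} if $a_j\dots a_{n-1}$ is good for every $0\le j<n$. We put
$$w_\ba(x)=\prod_{j=0}^{n-1}w_{a_j}(g^j(x)),\qquad W_n=\sum_{\ba\text{ hyperbolic},\ |\ba|=n}w_\ba .$$
\end{Definition}

There are finitely many good words of each length. For $x\in M^*$ the numbers $w_\ba(x)$ are the probabilities of a random word with independent letters, and $W_n(x)$ is the probability that $n$ is a hyperbolic time for it.

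\begin{Lemma}\label{words}
If $p$ is large, then $c\ge4$ and, for all $k\ge1$,
$$\sum_{\ba\text{ good},\ |\ba|=k}\ \prod_{i=0}^{k-1}2\kappa_{a_i}\le2^{-k}.$$
\end{Lemma}

\begin{proof}
Multiply each term by $\exp\big((1+1/T)\sum_i(\gamma(a_i)-c)\big)\ge1$, and then sum over all words. As $\gamma(a)\le a$, the result is at most
$$\Big(2C_0e^{-c}\sum_{a\le T}(T+|a|)e^{a/T}\Big)^k\le(CT^2e^{-c})^k .$$
Both $T$ and $c$ grow linearly with $p$.
\end{proof}

From now on $p$ is fixed so that Lemma~\ref{words} holds. Let $\theta=c/(2T)$ and
$$\nu_n^x=\frac1n\sum_{j=1}^nW_j(x)\,\delta_{g^j(x)} .$$
The following is Pliss' argument.

\begin{Lemma}\label{pliss}
If $x\in H$, then $\nu^x_n(M)\ge\theta$ for infinitely many $n$.
\end{Lemma}

\begin{proof}
For infinitely many $n$ we have $\sum_{j<n}\gamma(\log m(g^j(x)))\ge2cn$. Take such an $n$ and a word $\ba$ of length $n$ with $w_\ba(x)>0$. The sums $S_j=\sum_{i<j}(\gamma(a_i)-c)$ satisfy $S_n\ge(c-2)n\ge cn/2$. The running maximum $\max_{i\le j}S_i$ can only increase when $a_0\dots a_{j-1}$ is hyperbolic, and then by at most $T$. So $\ba$ has at least $\theta n$ hyperbolic initial segments. Now average over $\ba$.
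\end{proof}

\begin{Proposition}\label{BV}
There is $B_2$ such that, for Lebesgue almost every $x\in M^*$, every accumulation point of $(\nu^x_n)_n$ is absolutely continuous, with a density of norm at most $B_2$ in $L^{1+1/d}$.
\end{Proposition}

\begin{proof}
Let $X$ be a smooth vector field with $|X|\le1$, and let $\phi=\dv X$. Choose $\epsilon>0$ with $e^{\epsilon|\phi|}\le2$ and $\epsilon|\nabla\phi|\le1$. Let $\iota(\ba)$ be $1$ if $\ba$ is hyperbolic and $0$ otherwise. Define functions $u_\ba$ by $u_\emptyset=1$ and
$$u_{\ba b}=e^{\epsilon\iota(\ba b)\phi}\,\cl_bu_\ba ,$$
and put
$$Z_n=\sum_{|\ba|=n}\|u_\ba\|_1,\qquad v_n=\sum_{|\ba|=n}\iota(\ba)u_\ba .$$
The $\kappa_b$ are bounded away from zero. So Proposition~\ref{LY} gives a constant $B_1$, independent of $X$, such that
$$\var(u_{\ba b})\le2\var(\cl_bu_\ba)+2\|u_\ba\|_1\le2\kappa_b\big(\var(u_\ba)+B_1\|u_\ba\|_1\big).$$
Since $\var(u_\emptyset)=0$, it follows that
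$$\var(u_{a_0\dots a_{n-1}})\le B_1\sum_{j=0}^{n-1}\|u_{a_0\dots a_{j-1}}\|_1\prod_{i=j}^{n-1}2\kappa_{a_i}.$$
All final segments of a hyperbolic word are good. Hence, by Lemma~\ref{words},
\begin{equation}\label{varv}
\var(v_n)\le B_1\sum_{j=0}^{n-1}2^{j-n}Z_j\le B_1\max_{j<n}Z_j .
\end{equation}
On the other hand, $\sum_b\|\cl_bu\|_1\le\|u\|_1$ and $1-e^{-t}\le t$. Integrating by parts,
$$Z_n-Z_{n-1}\le\int(1-e^{-\epsilon\phi})v_n\le\epsilon\int v_n\dv X\le\epsilon\var(v_n).$$
Together with (\ref{varv}) and $Z_0=1$, this yields $Z_n\le e^{\epsilon B_1n}$.

By a change of variables and Jensen's inequality,
\begin{align*}
Z_n&=\int\sum_{|\ba|=n}w_\ba\exp\Big(\epsilon\sum_{j=1}^n\iota(a_0\dots a_{j-1})\,\phi\circ g^j\Big)d\leb\\
&\ge\int_{M^*}\exp\Big(\epsilon n\int\phi\,d\nu_n^x\Big)d\leb(x).
\end{align*}
So the set of $x\in M^*$ with $\int\phi\,d\nu^x_n>B_1+1$ has measure at most $e^{-\epsilon n}$. Apply the Borel--Cantelli lemma to a countable $C^1$-dense set of fields $X$. For almost every $x\in M^*$, every accumulation point $\nu$ then satisfies
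$$\int\dv X\,d\nu\le(B_1+1)\|X\|_\infty$$
for all smooth $X$. That is, the distributional gradient of $\nu$ is a measure of mass at most $B_1+1$. As $\nu(M)\le1$, the Sobolev embedding $BV\subset L^{1+1/d}$ finishes the proof.
\end{proof}

\section{Absolutely Continuous Invariant Measures}

We keep the notation of Section~\ref{s.hyp}. The map $g$ sends null sets to null sets. It is a local diffeomorphism outside $\cc$, so
\begin{equation}\label{null}
\leb(N)=0\ \Longrightarrow\ \leb\Big(M^*\cap\bigcup_{n\ge0}g^{-n}(N)\Big)=0 .
\end{equation}
Since $g$ is $C^2$, there is $L$ such that $m$ is $L$-Lipschitz and $|\nabla\log J|\le L/m$. For an acip $\mu$ of $g$, let $Y_\mu$ be the set where its density is positive. Finally, let
$$\chi(y)=\limsup_{n\to\infty}\frac1n\sum_{j<n}\log m(g^j(y))\in[-\infty,T].$$
By Birkhoff's theorem this is a limit, and $\chi\circ g=\chi$, almost everywhere for any invariant measure.

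The next lemma is a variation on the density argument of \cite{ABV}.

\begin{Lemma}\label{ball}
Let $\mu\ne0$ be a finite absolutely continuous $g$-invariant measure with $\chi>0$ $\mu$-almost everywhere. Then $\mu\ge t\mu'$ for some $t>0$ and some ergodic acip $\mu'$ of $g$ with $\int\log m\,d\mu'>0$. Moreover, there is an open ball $O$ with $\mu'(O)>0$ such that Lebesgue almost every point of $O$ has an iterate in $Y_{\mu'}$.
\end{Lemma}

\begin{proof}
Let $\hat\mu$ be the natural extension of $\mu$ to the backward orbits $\hat y=(y_0,y_1,\dots)$, $g(y_{n+1})=y_n$. Almost surely $\frac1n\sum_{i=1}^n\log m(y_i)\to\chi(y_0)>0$, and hence $\frac1n\log m(y_n)\to0$. So there are $\sigma>0$, $N\ge1$ and a set $\hat P$ of positive measure on which
$$\prod_{i=1}^nm(y_i)\ge e^{3\sigma n}/N,\qquad m(y_n)\ge e^{-\sigma n}/N\qquad(n\ge1).$$
Let $\eta>0$ be small and $r_i=6N\eta e^{-3\sigma i}$. For $\hat y\in\hat P$ we have $Lr_i/m(y_i)\le6LN^2\eta e^{-2\sigma i}$, and the sum of these numbers is small. So, over points $y_i'\in B(y_i,r_i)$, $1\le i\le n$, the products of $m$ and of $J$ differ from those over the $y_i$ by a factor at most $\sqrt2$.

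Lift a geodesic of length less than $3\eta$ starting at $y_0$ along $\hat y$. While the first $n$ lifts stay in these balls, the $i$-th one has length at most $3\sqrt2N\eta e^{-3\sigma i}<r_i$. So the lifts never leave the balls. Thus $g^n$ has an inverse branch on $B(y_0,3\eta)$ which sends $y_0$ to $y_n$, has image in $B(y_n,r_n)$, and has Jacobian constant up to a factor $2$. Choose a ball $O$ of radius $\eta$ such that $\hat P_O=\{\hat y\in\hat P:y_0\in O\}$ has positive measure.

\emph{We claim that if $Y=g^{-1}(Y)$ is a Borel set and $\hat\mu\{\hat y\in\hat P_O:y_0\in Y\}=2\alpha>0$, then $\leb(O\setminus Y)=0$.} Take a compact set $K\subset Y$ with $\mu(Y\setminus K)<\alpha$, and an open set $U\supset K$. The $\hat y\in\hat P_O$ with $y_n\in K$ form a set of measure at least $\alpha$. The images of $O$ under the corresponding branches of $g^{-n}$ are equal or disjoint. Their union $U_n$ satisfies $\mu(U_n)\ge\alpha$, so $\leb(U_n)\ge\alpha'$ for some $\alpha'>0$ depending only on $\alpha$ and $\mu$. For large $n$ we have $U_n\subset U$, and therefore
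$$\leb(U\setminus K)\ge\leb(U_n\setminus Y)\ge\frac{\alpha'}2\,\frac{\leb(O\setminus Y)}{\leb(O)} .$$
The left side can be made arbitrarily small, which proves the claim.

By the claim, for every invariant set $Y$, either $Y$ or its complement contains $y_0$ for almost all $\hat y\in\hat P_O$. Among the invariant sets that do contain these points, choose one of least $\mu$-measure. The normalized restriction $\mu'$ of $\mu$ to it is ergodic, and $\mu'(O)>0$. For the last assertion, apply the claim to $Y=\bigcup_k\bigcap_{n\ge k}g^{-n}(Y_{\mu'})$.
\end{proof}

\begin{Proposition}\label{acips}
There are finitely many ergodic acips $\mu_1,\dots,\mu_s$ of $g$, with $\int\log m\,d\mu_i>0$, such that Lebesgue almost every point of $H$ has a $g$-iterate in some $Y_{\mu_i}$.
\end{Proposition}

\begin{proof}
Let $\mathcal E$ be the set of ergodic acips of $g$ with $\int\log m\,d\mu>0$. The sets $Y_\mu$, $\mu\in\mathcal E$, are disjoint mod $0$, so $\mathcal E$ is countable. Each $\mu\in\mathcal E$ has a ball $O_\mu$ as in Lemma~\ref{ball}. By (\ref{null}), almost every $x\in H$ satisfies the conclusion of Proposition~\ref{BV} and has the following property: if its orbit visits some $O_\mu$, then it visits $Y_\mu$ and $x$ is in the basin of $\mu$. Fix such an $x$.

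By Lemma~\ref{pliss}, along some subsequence $\nu_n^x\to\nu$ with $\nu(M)\ge\theta$, and $\frac1n\sum_{j=1}^n\delta_{g^j(x)}\to\rho$. The measure $\rho$ is invariant and $\nu\le\rho$. Write $\rho=\rho_{ac}+\rho_{sing}$. Since $\nu$ is absolutely continuous, $\nu\le\rho_{ac}$. Since $g_*\rho_{sing}$ is singular, $\rho_{ac}\le g_*\rho_{ac}$. These two measures have the same mass, so $\rho_{ac}$ is invariant.

Next we check that $N=\{\chi<c-1\}$ has $\nu(N)=0$. Consider the closed set
$$K_k=\Big\{y:\prod_{i<k}m(g^i(y))\ge e^{(c-1)k}\Big\}.$$
If $j>k$ and $W_j(x)>0$, then $g^{j-k}(x)\in K_k$. Let $\nu^k$ be an accumulation point, along our subsequence, of $\frac1n\sum_{k<j\le n}W_j(x)\delta_{g^{j-k}(x)}$. It is carried by $K_k$, and satisfies $\nu^k\le\rho$ and $g^k_*\nu^k=\nu$. Hence
$$\nu(N)=\nu^k(g^{-k}(N))=\nu^k(N)\le\rho(N\cap K_k)\longrightarrow0\qquad(k\to\infty).$$

So Lemma~\ref{ball} applies to the restriction of $\rho_{ac}$ to $M\setminus N$, and $\rho\ge t\mu$ for some $\mu\in\mathcal E$ and $t>0$. Then $\rho(O_\mu)>0$, so the orbit of $x$ visits $O_\mu$. Therefore it visits $Y_\mu$, and $\rho=\mu$. Finally $\nu\le\mu$, and H\"older's inequality gives
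$$\theta\le\nu(Y_\mu)\le B_2\leb(Y_\mu)^{1/(d+1)} .$$
Only finitely many $\mu\in\mathcal E$ satisfy this.
\end{proof}

\section{Markov Structures}\label{s.markov}

Following \cite{P1}, a \emph{global Markov structure} for $f$ consists of a partition $\mathcal P$ (mod $0$) of $M$ into the open simplices of a finite triangulation, a countable partition $\mathcal P'$ (mod $0$) refining it, and a time function $\ell:\mathcal P'\to\mathbb N$. The induced map $F=f^\ell$ must send each $U\in\mathcal P'$ onto an element of $\mathcal P$ as a $C^2$ diffeomorphism, with
$$\|DF(x)^{-1}\|<\kappa,\qquad\log\Big|\frac{\det DF(x)}{\det DF(y)}\Big|\le K\dist(F(x),F(y))\qquad(x,y\in U)$$
for uniform constants $\kappa<1$ and $K$. The time function is \emph{integrable} if it is integrable for every acip of $F$.

Suppose that a map $g$ is a $C^2$ local diffeomorphism outside a set $\cc'$. This set is \emph{non-degenerate} if there are $B,\beta>0$ such that, for all $x\notin\cc'$,
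$$B^{-1}\dist(x,\cc')^\beta\le m(Dg(x))\le\|Dg(x)\|\le B\dist(x,\cc')^{-\beta},$$
and both $\log m(Dg)$ and $\log|\det Dg|$ change by at most $B\dist(x,y)\dist(x,\cc')^{-\beta}$ between $x$ and any $y$ with $\dist(x,y)<\dist(x,\cc')/2$.

\begin{T}[Pinheiro \cite{P1}]\label{pinheiro}
Let $g$ be a $C^2$ local diffeomorphism outside a non-degenerate set $\cc'$ for which the slow approximation condition holds. If $g$ satisfies (\ref{weak}) Lebesgue almost everywhere, then it has a global Markov structure with integrable time function.
\end{T}

The points of $\cc'$ need not be critical: we are free to declare additional points singular. This makes non-degeneracy available for every $C^2$ map. We return to the notation of the previous sections.

\begin{Lemma}\label{enlarge}
Let $\bar\mu$ be a finite measure with $\log m\in L^1(\bar\mu)$. There is a closed set $\cc'\supset\cc$, with $\cc'\setminus\cc$ countable, which is non-degenerate for $g$ and satisfies $\log\dist(\cdot,\cc')\in L^1(\bar\mu)$.
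\end{Lemma}

\begin{proof}
Let $\varrho=\min\{m/L,\varrho_0\}$, where $\varrho_0>0$ is small. This function is $1$-Lipschitz and $\varrho\le\dist(\cdot,\cc)$. Take a maximal disjoint family of balls $B_i=B(x_i,\varrho(x_i)/20)$ with $x_i\notin\cc$. For $x\notin\cc$, the ball $B(x,\varrho(x)/2)$ contains some $B_i$, by maximality. It meets a bounded number of them, all of radius comparable to $\varrho(x)$.

Choose a point $\xi_i\in B_i$ uniformly at random for each $i$, and put $\cc'=\cc\cup\{\xi_i\}_i$. This set is closed and $\dist(x,\cc')\le\varrho(x)\le m(x)/L$. If $\dist(x,y)<\dist(x,\cc')/2$, then $m\ge m(x)/2$ on the geodesic from $x$ to $y$. So the gradients of $\log m$ and $\log J$ are at most $2/\dist(x,\cc')$ there, and $\cc'$ is non-degenerate with $\beta=1$.

For $x\notin\cc$ and $t\le1/2$, the probability that $\dist(x,\cc')<t\varrho(x)$ is $O(t^d)$, uniformly in $x$. So the expectation of $\log(\varrho(x)/\dist(x,\cc'))$ is uniformly bounded. Since $\log\varrho\in L^1(\bar\mu)$, Fubini's theorem shows that almost every choice works.
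\end{proof}

\subsection{Proof of Theorem~\ref{criterion}}
Let $\mu_1,\dots,\mu_s$ be given by Proposition~\ref{acips}. By (\ref{null}), any property holding $\mu_i$-almost everywhere for all $i$ holds at some $g$-iterate of almost every point of $H$. We use this repeatedly.

Since $\mu_i(\cc)=0$, the measure $\tilde\mu_i=\frac1p\sum_{j<p}f^j_*\mu_i$ is an acip of $f$. It is ergodic, and its basin contains the $g$-basin of $\mu_i$. From $J\ge m^d$ we get $\log J\in L^1(\mu_i)$, so $\log|\det Df|\in L^1(\tilde\mu_i)$. As $m_1\ge|\det Df|/\|Df\|^{d-1}$, all the functions $\log m_k$ are $\tilde\mu_i$-integrable. By Kingman's theorem $\frac1n\log m_n$ converges $\tilde\mu_i$-almost everywhere to a constant, which is at least $\frac1p\int\log m\,d\mu_i>0$. This proves (a).

If the critical set $\cc_f$ of $f$ is not empty, then $m_1\le\mathrm{const}\cdot\dist(\cdot,\cc_f)$, so $\log\dist(\cdot,\cc_f)$ is $\tilde\mu_i$-integrable. By Birkhoff's theorem, at almost every point of $H$ the average in (\ref{slow}) converges to one of the numbers $\int-\log\dist_\delta(\cdot,\cc_f)\,d\tilde\mu_i$. These tend to $0$ with $\delta$. Birkhoff's theorem for $f^k$ and $\log m_k$ gives the rest of (b).

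Suppose now that $H$ has full measure. Apply Lemma~\ref{enlarge} to $\bar\mu=\sum_i\mu_i$. The set $\cc'$ is null, because $\cc\cap H=\emptyset$. The argument of the last paragraph shows that $g$ satisfies the slow approximation condition with respect to $\cc'$. It also satisfies (\ref{weak}) almost everywhere, with the constant $\min_i\int\log m\,d\mu_i$. Theorem~\ref{pinheiro} gives a global Markov structure for $g$ with integrable time function. Multiplying the time function by $p$, we get one for $f$.

For the converse, let $\mu$ be an ergodic expanding acip of $f$. By Kingman's theorem $\int\log m_p\,d\mu>0$ for some $p$. By dominated convergence $\int\gamma_\delta(\log m_p)\,d\mu>0$ for small $\delta$. Birkhoff's theorem for $f^p$ then gives $\mu\{\Lambda_{p,\delta}>0\}>0$. \qed

\subsection{Proof of Theorem~\ref{SRB} and of the Main Theorem}
If $r=\infty$, replace it by an integer with $R(f)/r<\lambda$. Let $\epsilon=\lambda-R(f)/r$, and choose $q$ with $\frac1{pq}\log^+\max m_{pq}\le R(f)+\epsilon/2$. We have $\gamma_1(t)=\frac r{r-1}(t-t^+/r)$. So, by (\ref{multiples}), on the set $\{\lambda_p\ge\lambda\}$,
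$$\Lambda_{pq,1}\ge\frac r{r-1}\Big(\lambda-\frac{R(f)+\epsilon/2}r\Big)>\frac\epsilon2 ,$$
and Theorem~\ref{criterion} applies. \qed

\begin{Remark}\label{contains}
Let $f$ be $C^2$ and satisfy the hypotheses of \cite{P1}, with $\lambda_p\ge\lambda$ almost everywhere. Non-degeneracy gives, for small $\delta$ and $\delta'=(B\delta)^{1/\beta}$,
$$(\log\delta^p-\log m_p(x))^+\le\beta\sum_{i<p}-\log\dist_{\delta'}(f^i(x),\cc).$$
Hence (\ref{slow}) implies $\Lambda_{p,\delta^p}>\lambda/2$ almost everywhere when $\delta$ is small.
\end{Remark}

\begin{Remark}\label{sharp}
Theorem~\ref{SRB}(a) also holds when $M$ has a boundary: extend $f$ to the double of $M$, and note that $R(f)$ was only used along orbits in $M$. For every finite $r$, Burguet \cite[Appendix~A]{B1} constructed a $C^r$ interval map $h$ and a set of positive measure which has exponent $R(h)/r$ and lies in the basin of a Dirac measure (see also \cite[Section~1]{De}). Multiplying $h$ by a strongly expanding linear map of $\TT^{d-1}$ does not change the functions $m_p$. So in no dimension can the inequality $\lambda>R(f)/r$ be relaxed.
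\end{Remark}

\section{Nonzero Exponents without SRB Measures}

We now prove Theorem~\ref{example}; the notation of the previous sections is no longer in force. The map is a perturbation of a skew product. The base is a two-dimensional clock which slows down forever, and the fibre has one expanding direction. Once in each turn of the clock, two very small shears exchange this direction with one of the two directions of the base. So the three directions take turns at being expanded, although every orbit converges to a set on which the base does not move.

\subsection{The fibre}
We treat both cases together. In case (a), $N=\TT$, $E(q)=2q$, $K=2$ and $u=1$. In case (b), $N=\TT^2$, $E=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and $u$ is a unit eigenvector with eigenvalue $K$. Let $(x,y)$ be linear coordinates near $0$ along $u$ and along the stable direction. The forms $dx$ and $dy$ are globally defined. In case (a), $y$ is to be omitted throughout.

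\begin{Lemma}\label{sink}
There are a smooth function $\eta:N\to\RR$, a neighborhood $Q=\{|x|,|y|<\varepsilon\}$ of $0$ and constants $\mu_0,\vartheta\in(0,1)$ such that $\partial_u\eta<K$, $\eta=(K-\mu_0)x$ on $Q$, and the map $S=E-\eta u$ satisfies $\leb(N\setminus S^{-n}(Q))=O(\vartheta^n)$.
\end{Lemma}

\begin{proof}
In case (a) let $Q=(-\frac15,\frac15)$. Take a smooth $S$ of degree two with $S'>0$, $S(x)=x/2$ on $Q$, $S([-\frac14,\frac14])\subset Q$, and $S'\ge3$ on $[\frac14,\frac34]$. The points that remain in $[\frac14,\frac34]$ for $n$ iterates form a set of measure at most $(2/3)^n$.

In case (b) let $S$ be the inverse of Smale's derived-from-Anosov diffeomorphism of $E^{-1}$ (see \cite{Ro}). It is obtained from $E$ by moving points along the lines parallel to $u$, it is linear near the sink $0$, and the complement of the basin of $0$ is a hyperbolic basic set which is a repeller. For a basic set of a $C^2$ diffeomorphism which is not an attractor, the volume of the set of points staying in a small neighborhood for $n$ iterates decays exponentially \cite[Chapter~4]{Bw}. The points outside this neighborhood enter $Q$ in bounded time.
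\end{proof}

Fix a smooth $\kappa:\TT\to[0,1]$, equal to $1$ on $[\frac18,\frac38]$ and to $0$ on $[\frac12,1]$, and put
$$h_\sigma=E-\kappa(\sigma)\eta u\qquad(\sigma\in\TT).$$
Each $h_\sigma$ is a local diffeomorphism homotopic to $E$. On $Q$ it is given by $(x,y)\mapsto(\mu(\sigma)x,y/K)$, where $\mu=K-\kappa(K-\mu_0)$.

\subsection{The clock}
The base is the torus $\TT\times(\RR\cup\{\infty\})$, with coordinates $(\sigma,w)$ and chart $1/w$ near $w=\infty$. Call a smooth function on $\{w\ne\infty\}$ \emph{flat} if it and all its derivatives decay faster than any power of $|w|$. Flat functions extend smoothly by zero to $w=\infty$.

Let $I=[\frac58,\frac78]$. Choose a smooth $\alpha:\TT\to[1,3]$ such that
\begin{itemize}
\item $\alpha=1$ on $[\frac38,\frac12]$, $\alpha\le2$ on $[0,\frac12]$, and $\alpha=2$ near $\frac14$;
\item $\alpha=3$ exactly on $I$.
\end{itemize}
Choose also a smooth $\beta:\TT\to[-1,1]$, supported in $I$, with $\int\beta=0$ and $\beta\not\equiv0$. Let $V:\RR\to(0,\infty)$ be smooth, with $V(s)=e^s$ for $s\le-1$ and
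$$\frac1{V(s)}=\big(2+\beta(s)\sin\log s\big)\,e^{\alpha(s)\sqrt s}\qquad\text{for }s\ge1 .$$

On the open set where $w$ is finite and $w-\sigma\notin\ZZ$ we use coordinates $(s,\theta)\in\RR\times(0,1)$, given by $\sigma=s\bmod1$ and $w=s+\theta$. Let $\zeta:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Define
$$v=V\big(w-\zeta(s\theta)\,\zeta(s(1-\theta))\,\theta\big)$$
on that set, and $v=V(w)$ where $w-\sigma\in\ZZ$. This function is smooth, positive and flat. So $v(\partial_\sigma+\partial_w)$ is a smooth vector field on the torus. Let $\varphi$ be its time-one map. It preserves $\theta$, and $w\to+\infty$ along every orbit with $w\neq\infty$. Put
$$f_0(\sigma,w,q)=(\varphi(\sigma,w),h_\sigma(q)).$$
This is a $C^\infty$ covering map of degree $|\det E|$, so a diffeomorphism in case (b).

On the forward invariant region $\Omega=\{s\min(\theta,1-\theta)\ge1\}$ we have $v=V(s)$. Let $\tau(s)=\int_0^s1/V$. We say that a point is at \emph{level} $j\in\ZZ$ if $j<\tau(s)<j+1$, and we give it the coordinates $(t,q)$, where $t=(t_1,t_2)=(\tau(s)-j,\theta)\in(0,1)^2$. In $\Omega$ the map $f_0$ goes from level $j$ to level $j+1$ by
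\begin{equation}\label{f0}
(t,q)\longmapsto\big(t,\,h_{\tau^{-1}(j+t_1)}(q)\big).
\end{equation}
The derivatives of $\tau^{-1}$ of every positive order are bounded, and those of $\tau$ are $e^{O(\sqrt k)}$ on $[k,k+1]$.

The $k$-th \emph{cycle} runs from level $a_k$ to level $a_{k+1}$, where
$$a_k=\lfloor\tau(k)\rfloor,\quad a_k'=\lceil\tau(k+\tfrac18)\rceil,\quad b_k=\lfloor\tau(k+\tfrac14)\rfloor,\quad c_k=\lceil\tau(k+\tfrac12)\rceil .$$
The choice of $V$ gives the following description of the fibre map in (\ref{f0}).
\begin{itemize}
\item It is $S$ at the levels $a_k'\le j<b_k$, and $b_k-a_k'\asymp e^{2\sqrt k}$.
\item Of the levels $b_k\le j<c_k$, it is $S$ at an initial block of length $\asymp e^{2\sqrt k}$. There are $O(e^{\sqrt k})$ others.
\item It is $E$ at the $n_k=a_{k+1}-c_k$ levels $c_k\le j<a_{k+1}$.
\end{itemize}
By dominated convergence, and since $\int\beta=0$, we have $n_k\sim\frac12e^{3\sqrt k}$. Consequently
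\begin{equation}\label{times}
n_{k+1}\sim n_k,\qquad c_k-a_k=o(n_k),\qquad a_k\sim\sum_{l<k}n_l,\qquad n_k=o(a_k).
\end{equation}
Define
$$M_k(t_1)=\prod_{j=b_k}^{c_k-1}\mu\big(\tau^{-1}(j+t_1)\big).$$
By the second item above, $M_k$ and each of its derivatives are $O(e^{-2k})$, and for large $k$ all the partial products starting at $j=b_k$ are at most $1$.

\subsection{The perturbation}
Let $\varrho(t)$ be the distance from $t$ to the boundary of the unit square, and let
$$\psi_k(t)=\prod_{i=1,2}\zeta(kt_i/4)\,\zeta(k(1-t_i)/4).$$
This function vanishes where $\varrho\le2/k$ and equals $1$ where $\varrho\ge4/k$. Let $\xi=\eta/(K-\mu_0)$, so that $\xi=x$ on $Q$. Let $i=i(k)$ be $1$ for odd $k$ and $2$ for even $k$, and let $\mathbf e_1,\mathbf e_2$ be the standard basis of $\RR^2$.

Take parameters $\omega_k\in[0,1]^{\dim N}$ and a large $k_0$. We define a map $\Phi$ by the following formulas for $k\ge k_0$, and as the identity elsewhere:
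\begin{align*}
\Phi(t,q)&=\big(t,\ q+\psi_k(t)e^{-k}\omega_k\big)&&\text{at level }a_k',\\
\Phi^{-1}(t,q)&=\big(t-\psi_k(t)e^kM_k(t_1)\xi(q)\mathbf e_i,\ q\big)&&\text{at level }b_k,\\
\Phi(t,q)&=\big(t,\ q-\psi_k(t)e^{-k}t_iu\big)&&\text{at level }c_k .
\end{align*}
The displacements are supported in $\{\varrho\ge2/k\}$, and are $O(k^le^{-k})$ in the $C^l$ norm for each $l$. So, if $k_0$ is large, each formula defines a diffeomorphism of its level. Passing to the coordinates $(\sigma,w,q)$ costs a factor $e^{O(\sqrt k)}$ in each $C^l$ norm, so the displacements are flat. Hence $\Phi$ is a $C^\infty$ diffeomorphism, tangent to the identity along $\{w=\infty\}$. We put
$$f=f_0\circ\Phi .$$

\subsection{Proof of Theorem~\ref{example}}
We show that almost every choice of $\omega=(\omega_k)$, for the product of the uniform measures, has the required properties.

\subsubsection*{The motion of the base}
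Suppose that the $f_0$-orbit of $z$ reaches one of the levels $a_k',b_k,c_k$, $k\ge k_0$, with $\varrho(t)\ge2/k$. Consider the first time this happens. Until then the $f$-orbit is the $f_0$-orbit, so this time and $k=k(z)$ do not depend on $\omega$. Afterwards $t$ moves by at most $\sum_{l\ge k}O(e^{-l})<1/k$ in total. Thus $\varrho(t)\ge1/k$ forever, the orbit stays in $\Omega$, and it climbs one level at each step. In every cycle $l>4k(z)$ it lies in the interior of $\{\psi_l=1\}$.

If this never happens, the $f$-orbit of $z$ is its $f_0$-orbit. Such a $z$ has $w=\infty$, or $w-\sigma\in\ZZ$, or an $f_0$-iterate with $\tau(s)\in\ZZ$. Indeed, any other $f_0$-orbit eventually stays in $\Omega$ with a constant $t\in(0,1)^2$. So these points form a null set, independent of $\omega$.

In either case $w\to\infty$ along the orbit. Hence every invariant probability is carried by $\{w=\infty\}$, and is singular. On this set $Df$ preserves the form $d(1/w)$, so there is a zero exponent.

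\subsubsection*{Capture by the sink}
Fix $z$ outside the null set above, and let $k>4k(z)$. The point at which the orbit arrives at level $a_k'$ depends only on the $\omega_l$ with $l<k$. Given these, after $\Phi$ is applied the coordinate $q$ has a density bounded by $e^{2k}$. It is then iterated $b_k-a_k'$ times by $S$. By Lemma~\ref{sink}, the probability that $q\notin Q$ at level $b_k$ is $O(e^{2k}\vartheta^{b_k-a_k'})$, which is summable. By the Borel--Cantelli lemma and Fubini's theorem, almost every $\omega$ has the following property: for Lebesgue almost every $z$, we have $q\in Q$ at level $b_k$ for all large $k$. Fix such $\omega$ and $z$.

\subsubsection*{The exponents}
Let $k$ be large and $i=i(k)$. Follow a point close to the orbit of $z$ through the $k$-th cycle. It starts at level $a_k$ with some $t=t^0$, and reaches level $b_k$ with the same $t^0$ and with $q=(x^0,y^0)\in Q$. There $\Phi$ replaces $t^0$ by the point $t$ with
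$$t^0=t-e^kM_k(t_1)x^0\,\mathbf e_i .$$
The fibre coordinate stays in $Q$ up to level $c_k$, where it arrives with $x=M_k(t_1)x^0$. Then $\Phi$ changes $x$ into
$$M_k(t_1)x^0-e^{-k}t_i=-e^{-k}t^0_i ,$$
which does not depend on $x^0$. The cycle ends with $n_k$ iterates of $E$.

Let $G_k$ be the derivative of the passage from level $a_k$ to level $a_{k+1}$ along the orbit of $z$. Each step multiplies $dy$ by $1/K$, so the three-dimensional bundle $F=\ker dy$ is invariant. In case (a), $F$ is the whole tangent space. For a vector $X=(X_1,X_2,X_x)\in F$, in the coordinates $(t_1,t_2,x)$, the image $X'=G_kX$ satisfies
\begin{equation}\label{Gk}
X'_{3-i}=X_{3-i},\qquad X'_x=-K^{n_k}e^{-k}X_i,\qquad|X'_i|\le e^{o(n_k)}|X| .
\end{equation}
The last bound holds because $t$ only changes at level $b_k$, which is reached after $o(n_k)$ steps with uniformly bounded derivatives. Consider the norms
$$\|X\|_k=\max\big\{|X_{i(k)}|,\ K^{-n_k/3}|X_{3-i(k)}|,\ K^{-2n_k/3}|X_x|\big\}.$$
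If $\|X\|_k\le1$, then (\ref{Gk}) gives
$$|X'_{3-i}|\le K^{n_k/3},\qquad|X'_i|\le K^{2n_k/3+o(n_k)},\qquad|X'_x|\le K^{n_k}.$$
Since $i(k+1)=3-i$ and $n_{k+1}\sim n_k$, we conclude that
$$\|G_kX\|_{k+1}\le K^{n_k/3+o(n_k)}\|X\|_k .$$
Comparing $\|\cdot\|_k$ with a Riemannian norm, or stopping in the middle of the $k$-th cycle, costs a factor $e^{O(n_k)}=e^{o(a_k)}$. Replace $z$ by an iterate, so that all the above holds from time $0$. By (\ref{times}),
\begin{equation}\label{top}
\|Df^n(z)|_F\|\le K^{n/3+o(n)} .
\end{equation}

The orbit converges to $\{w=\infty\}$, where $\det Df=\det Dh_\sigma$. By (\ref{times}), $h_\sigma=E$ for a set of iterates of density one. Thus $|\det Df^n(z)|=|\det E|^ne^{o(n)}$, and in both cases $|\det Df^n(z)|_F|=K^{n+o(n)}$. As $\dim F=3$, this and (\ref{top}) force all three singular values of $A_n=Df^n(z)|_F$ to be $K^{n/3+o(n)}$. This gives the exponents in case (a).

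In case (b), write $Df(f^j(z))\,\partial_y=K^{-1}\partial_y+p_j$, where the vectors $p_j\in F$ are bounded. The vector
$$X^s=\partial_y-\sum_{j\ge0}K^{-j}A_{j+1}^{-1}p_j$$
satisfies
$$Df^n(z)X^s=K^{-n}\partial_y-A_n\sum_{j\ge n}K^{-j}A_{j+1}^{-1}p_j ,$$
which has norm $K^{-n+o(n)}$. So $X^s$ has exponent $-\log K$, and every vector outside its span has exponent $\frac13\log K$.

\subsubsection*{The time averages}
Consider the continuous observable $\beta(\sigma)$. Its value at level $j$ differs by $o(1)$ from the mean of $\beta\circ\tau^{-1}$ on $[j,j+1]$. So its sum along the orbit up to level $a_k$ is $\int_0^k\beta/V+o(a_k)$. Moreover,
$$\int_l^{l+1}\frac\beta V=e^{3\sqrt l}\Big(\sin(\log l)\int\beta^2+o(1)\Big).$$
The indices $l\ge k-k^{2/3}$ carry all but a vanishing fraction of $a_k\sim\frac12\sum_{l<k}e^{3\sqrt l}$, and for them $\log l=\log k+o(1)$. Hence the time average of $\beta$ up to level $a_k$ is
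$$2\sin(\log k)\int\beta^2+o(1),$$
which does not converge. So $z$ belongs to no basin. \qed

\end{document}
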